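\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\rem}[1]{\par\smallskip\noindent{\small{\bfseries Remark.} #1\par}\smallskip}

\begin{document}

\title[Retractive algebras]{Retractive algebras:\\
the ultrafilter axiom and the problem of measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ultrafilter axiom says that every proper filter is contained in an ultrafilter. We show that, even with dependent choice, it gives neither a Vitali set, nor a Hamel basis, nor a discontinuous linear operator on a Banach space. If an inaccessible cardinal is consistent, it does not give an uncountable well orderable set of reals. If a measurable cardinal is consistent, it is compatible with a countably additive, translation invariant extension of Lebesgue measure to \emph{all} sets of reals. The proofs rest on:\\
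-~~The notion of \emph{retractive algebra}, a Boolean algebra with a group action whose symmetric model always satisfies the ultrafilter axiom.\\
-~~Two constructions of such algebras, one from minimal flows and one from invariant measures.
\end{abstract}

\maketitle

\section*{Introduction}
When dependent choice (DC) is not enough for a proof in analysis, one usually calls on an ultrafilter or on a well ordering of $\RR$. In~\cite{kr1}, Krivine extracts programs from the proofs which use DC and either a non trivial ultrafilter on $\NN$ or such a well ordering. He handles the weaker axiom by a separate forcing, because this can lead to simpler programs. His later papers give models of ZF + DC in which $\RR$ is far from well orderable (\cite{kr2}, see also~\cite{ka2}), and a program for the full axiom of choice~\cite{kr3}.

One ultrafilter on $\NN$ is seldom sufficient. What is really used is the \emph{ultrafilter axiom}:

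\centerline{UF: \emph{every proper filter, on any set, is contained in an ultrafilter.}}

In ZF, it is equivalent to the Boolean prime ideal theorem, to the compactness theorem of logic and to Tychonoff's theorem for Hausdorff spaces; it implies the Hahn--Banach theorem. The distinction made in~\cite{kr1} therefore leads to a basic question: \emph{how much of a well ordering of $\RR$ is already contained in} DC + UF?

Halpern and L\'evy~\cite{hl} proved that UF does not well order $\RR$, and Pincus~\cite{pi} that DC + UF does not imply the axiom of choice; see~\cite{ra} for recent work on such models. But the Halpern--L\'evy model still has a Vitali set~\cite{pp} and a Hamel basis~\cite{bswy}. On the other side, Solovay showed that ZF + DC is compatible with a translation invariant extension of Lebesgue measure to all sets of reals (see~\cite{sa}) and, from an inaccessible cardinal, with their Lebesgue measurability~\cite{so1}. UF contradicts this last statement~\cite{si}, and it even implies the Banach--Tarski paradox~\cite{pa}. Di Prisco and Todorcevic~\cite{dt} showed that \emph{one} ultrafilter on $\NN$ can be added to Solovay's model without creating a Vitali set; Larson and Zapletal~\cite{lz1,lz2} treat several other particular cases of UF. As far as we know, it was open, even without DC, whether UF itself gives a Vitali set or a Hamel basis.

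We prove that ZF + DC + UF is consistent with each of the following statements:

i)~there is no injection from $\RR/\QQ$ into $\RR$ (theorem~\ref{model1});\\
ii)~every well orderable set of reals is countable (theorem~\ref{model2});\\
iii)~Lebesgue measure extends to a countably additive, translation invariant measure defined on all subsets of $\RR$ (theorem~\ref{model3}).

For (i) we assume only the consistency of ZF; for (ii), that of an inaccessible cardinal, which is necessary; for (iii), that of a measurable cardinal. By (iii), Vitali's negative solution of Lebesgue's problem of measure cannot be obtained from DC + UF, although these axioms produce sets which are not Lebesgue measurable.

In all three models there is no Vitali set and no Hamel basis, the field $\CC$ has only two automorphisms, and every linear map from a Banach space into a normed space is continuous (theorem~\ref{conseq}). One can thus keep the compactness tools of functional analysis and still have automatic continuity.

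The method does not use the Halpern--L\"auchli theorem or any other partition theorem. We fix a group of symmetries, and we enlarge the Boolean algebra on which it acts until it satisfies an equivariant form of Sikorski's extension theorem. The symmetric model then satisfies UF, whatever the group (theorem~\ref{uf}). This leaves us free to choose the group for another purpose. The closest earlier idea is due to Blass~\cite{bl}, who characterized the permutation models of UF by means of extreme amenability. Our first construction replaces his fixed point with a generic point of the universal minimal flow of Ellis~\cite{el}. Our second construction is combined with Solovay's formula for a real valued measure in a random extension~\cite{so2}.

We do not know whether the measurable cardinal is needed for (iii), nor whether DC + UF is compatible with the perfect set property for all sets of reals.

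\rem{This paper is about the strength of the two axioms compared in~\cite{kr1}. The behavior of the associated programs, which is the main problem raised there, is not studied here.}

\section{Retractive algebras}
We work in ZFC, unless otherwise stated. Let $\Gamma$ be a group and $\F$ a \emph{normal filter} of subgroups of $\Gamma$: a non empty set of subgroups, closed under finite intersection, conjugation and passage to a larger subgroup.

A \emph{$\Gamma$-algebra} is a Boolean algebra $A$, with $0\ne1$, on which $\Gamma$ acts by automorphisms, in such a way that the stabilizer of each element belongs to $\F$. A \emph{morphism} is a Boolean homomorphism which commutes with the action.

A subalgebra $A$ of $B$ is \emph{regular} if every maximal antichain of $A$ is maximal in $B$; equivalently, every least upper bound which exists in $A$ remains so in $B$.

A $\Gamma$-algebra $\A$ is called \emph{retractive} if, whenever $\A$ is a regular invariant subalgebra of a $\Gamma$-algebra $B$, there is a morphism $h:B\to\A$ which is the identity on $\A$.

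{\bfseries Notation.} If $H$ is a subgroup of $\Gamma$, then $A^H$ is the subalgebra of the elements of $A$ fixed by $H$. The completion of $A$ is denoted by $\overline{A}$; the action of $\Gamma$ extends uniquely to it.

\begin{lem}\label{complete}
If $\A$ is retractive, every element of $\overline{\A}$ whose stabilizer is in $\F$ belongs to $\A$.
\end{lem}

\begin{proof}
These elements form a $\Gamma$-algebra $B$ in which $\A$ is dense, hence regular. Let $h:B\to\A$ be a morphism which is the identity on $\A$. It is injective, by density. Since $h(h(b))=h(b)$, we have $b=h(b)$ for every $b\in B$.
\end{proof}

\subsection*{Symmetric models}
Let $\M$ be a countable transitive model of ZFC, the \emph{ground model}; statements of relative consistency follow in the usual way. In $\M$, we take $\Gamma$, $\F$ and a retractive $\Gamma$-algebra $\A$. Let $G$ be an $\M$-generic ultrafilter on $\A$.

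A \emph{name} $\dot x$ is a set of pairs $(\dot y,a)$, where $\dot y$ is a name and $a\in\A$. We put:
\[
\dot x_G=\{\dot y_G\;;\;(\dot y,a)\in\dot x,\ a\in G\},\qquad
\gamma\dot x=\{(\gamma\dot y,\gamma a)\;;\;(\dot y,a)\in\dot x\}.
\]
A name is \emph{symmetric} if its stabilizer is in $\F$ and all the names which occur in it are symmetric. The values of the symmetric names form the \emph{symmetric model} $\N$.

We denote by $\|F\|\in\overline{\A}$ the Boolean value of a formula $F$, \emph{always in the sense of the full extension} $\M[G]$. We use two classical facts \cite[lemmas 14.37 and 15.51]{je}:

$\bullet$~~$\N$ is a transitive model of ZF, and $\M\subset\N\subset\M[G]$;\\
$\bullet$~~$\|F(\gamma\dot x_1,\ldots,\gamma\dot x_n)\|=\gamma\|F(\dot x_1,\ldots,\dot x_n)\|$.

By lemma~\ref{complete}, it follows that \emph{$\|F(\dot x_1,\ldots,\dot x_n)\|\in\A$ when the $\dot x_i$ are symmetric}.

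The canonical name $\check x$ of $x\in\M$ is fixed by $\Gamma$. The canonical name $\langle\dot x_1,\ldots,\dot x_n\rangle$ of a pair, or of a finite sequence, is symmetric when the $\dot x_i$ are, and its formation commutes with $\Gamma$. For each $Y\in\N$, there is in $\M$ an invariant set of symmetric names which contains a name of every element of $Y$: take all the translates of the names which occur in a symmetric name of $Y$.

\begin{lem}\label{subsets}
Let $E\in\M$ and $Z\in\N$, $Z\subset E$. There exist $H\in\F$ and a function $u:E\to\A^H$ in $\M$ such that $Z=\{e\in E\;;\;u(e)\in G\}$.
\end{lem}

\begin{proof}
Take a symmetric name $\dot Z$ of $Z$, its stabilizer $H$, and $u(e)=\|\check e\in\dot Z\|$.
\end{proof}

\subsection*{Dependent choice}
The following criterion is known~\cite{ka1}. An algebra satisfies the \emph{$\kappa$-chain condition} if its antichains have cardinality $<\kappa$.

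\begin{prop}\label{dc}
Suppose that, in $\M$, $\kappa$ is regular and uncountable, $\A$ satisfies the $\kappa$-chain condition and $\F$ is closed under intersections of fewer than $\kappa$ groups. Then every function $f\in\M[G]$ from an ordinal $\lambda<\kappa$ into $\N$ belongs to $\N$. In particular, $\N$ satisfies {\rm DC}, and even {\rm DC}$_\lambda$ for $\lambda<\kappa$.
\end{prop}

\begin{proof}
Let $\dot f$ be a name of $f$. For $\xi<\lambda$, let $D_\xi$ be the set of the non zero $a\in\A$ such that $a\le\|\dot f(\check\xi)=\dot x\|$ for some symmetric $\dot x$. In $\M$, choose an antichain $W_\xi$ maximal in $D_\xi$ and, for each $a\in W_\xi$, such a name $\dot x_{\xi,a}$. Since $G$ meets $D_\xi$, it meets $W_\xi$. Thus
$\{(\langle\check\xi,\dot x_{\xi,a}\rangle,a)\;;\;\xi<\lambda,\ a\in W_\xi\}$
is a name of $f$. It is symmetric, because it is built from fewer than $\kappa$ symmetric names and elements of $\A$.

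The sequences required by dependent choice exist in $\M[G]$, which satisfies ZFC; therefore they are in $\N$.
\end{proof}

\section{The ultrafilter axiom}
We first reduce UF to the case of filters which have an invariant name.

{\bfseries Notation.} $X^*$ is the set of finite sequences of elements of $X$. A \emph{cone} of $X^*$ is the set of the sequences in which finitely many given elements of $X$ all occur. Cones are non empty, and the intersection of two cones is a cone.

\begin{lem}[ZF]\label{cones}
Suppose that $\mathcal P(Y)\subset X$, and that some ultrafilter $\U$ on $X^*$ contains all the cones. Then every proper filter $\Phi$ on $Y$ is contained in an ultrafilter.
\end{lem}

\begin{proof}
For $s\in X^*$, we define a proper filter $\Phi_s$ as follows. We start with $\Phi$ and read the terms of $s$ in order; when a term is a subset of $Y$ whose complement is not in the current filter, we add it to this filter. Thus $\Phi_s\supset\Phi$, and $\Phi_s$ contains $Z$ or $Y\setminus Z$ for each $Z\subset Y$ which occurs in $s$. It follows that
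$\{Z\subset Y\;;\;\{s\;;\;Z\in\Phi_s\}\in\U\}$
is an ultrafilter which contains $\Phi$.
\end{proof}

\begin{thm}\label{uf}
The symmetric model of a retractive algebra satisfies {\rm UF}.
\end{thm}

\begin{proof}
Let $Y\in\N$, and let $\Sigma$ be an invariant set of symmetric names which contains a name of each subset of $Y$ in $\N$. The name $\dot X=\Sigma\times\{1\}$ is fixed by $\Gamma$; let $X$ be its value. By lemma~\ref{cones}, it suffices to find, in $\N$, an ultrafilter on $X^*$ which contains the cones. For $s\in\Sigma^*$, let $\dot s$ be the canonical name of the corresponding sequence; thus $X^*=\{\dot s_G\;;\;s\in\Sigma^*\}$.

$\bullet$~~\emph{The algebra of subsets of $X^*$.} We work in $\M$. The group $\Gamma$ acts on the functions $u:\Sigma^*\to\A$ by $(\gamma u)(\gamma s)=\gamma(u(s))$. Let $B$ be the set of those $u$ whose stabilizer is in $\F$ and which satisfy:
\[
\|\dot s=\dot t\|\land u(s)=\|\dot s=\dot t\|\land u(t)\quad\text{for all }s,t\in\Sigma^*.
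\]
With the pointwise operations, $B$ is a $\Gamma$-algebra. We identify $\A$ with the subalgebra of constant functions.

For $u\in B$, we put $\dot u=\{(\dot s,u(s))\;;\;s\in\Sigma^*\}$. The map $u\mapsto\dot u$ commutes with $\Gamma$, so that $\dot u$ is symmetric. By the displayed condition, $\|\dot s\in\dot u\|=u(s)$. Therefore $u\mapsto\dot u_G$ is a Boolean homomorphism from $B$ into $\mathcal P(X^*)\cap\N$. It is surjective: if $\dot Z$ is a symmetric name of a subset of $X^*$, take $u(s)=\|\dot s\in\dot Z\|$.

$\bullet$~~\emph{The retraction.} For $u\in B$, we put:
\[
n(u)=\|\dot u\text{ is disjoint from some cone of }\dot X^*\|.
\]
We have $n(\gamma u)=\gamma n(u)$, \ $n(u\lor v)=n(u)\land n(v)$, \ $n(1)=0$ \ and \ $n(a\land u)=\neg a\lor n(u)$ for $a\in\A$. Thus $J=\{u\;;\;n(u)=1\}$ is an invariant ideal, and:
\[
a\land u\in J\ \Leftrightarrow\ a\le n(u)\qquad(a\in\A,\ u\in B).
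\]
With $u=1$, this shows that $\A$ embeds in $B/J$. It also shows that $\A$ is regular in $B/J$: if $a\land u\in J$ for every $a$ in a maximal antichain of $\A$, then $n(u)=1$. Since $\A$ is retractive, we obtain a morphism $h:B\to\A$ which vanishes on $J$ and is the identity on $\A$.

$\bullet$~~\emph{The ultrafilter.} The name $\{(\dot u,h(u))\;;\;u\in B\}$ is fixed by $\Gamma$, so its value $\U$ is in $\N$. Suppose that $\dot u_G=\dot v_G$, and let $a=\|\dot u=\dot v\|\in G$. Then $a\land u=a\land v$, and therefore $a\land h(u)=a\land h(v)$. It follows that, for every $u\in B$:
\[
\dot u_G\in\U\ \Leftrightarrow\ h(u)\in G.
\]
Since $h$ is a homomorphism, $\U$ is an ultrafilter on $X^*$ in $\N$.

Finally, let $\dot y\in\Sigma$ and $u(s)=\|\dot y\text{ does not occur in }\dot s\|$. We have $u\in J$, hence $\dot u_G\notin\U$. This shows that $\U$ contains all the cones.
\end{proof}

\section{Minimal algebras}
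A $\Gamma$-algebra $A$ is \emph{minimal} if, for each $a\ne0$, there exist $\gamma_1,\ldots,\gamma_n\in\Gamma$ such that $\gamma_1a\lor\ldots\lor\gamma_na=1$. In other words, $\{0\}$ is its only proper invariant ideal. The union of a chain of minimal algebras is minimal.

\begin{lem}\label{size}
If $A$ is minimal and $H$ is a subgroup of $\Gamma$, then $|A^H|\le2^{[\Gamma:H]}$.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be an ultrafilter on $A$. The map $a\mapsto\{\gamma H\;;\;\gamma a\in\mathfrak p\}$ is a Boolean homomorphism from $A^H$ into $\mathcal P(\Gamma/H)$. If $a\ne0$, some translate of $a$ is in $\mathfrak p$, by minimality. Thus it is injective.
\end{proof}

\begin{thm}\label{exist}
Every minimal algebra $A$ is an invariant subalgebra of a minimal retractive algebra.
\end{thm}

\begin{proof}
By lemma~\ref{size}, minimal algebras have cardinality at most $2^{|\Gamma|}$. A transfinite sequence of proper minimal extensions, which starts with $A$ and takes unions at limit stages, must therefore stop. We get a minimal $\A\supset A$ which has no proper minimal extension.

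Let $\A$ be an invariant subalgebra of a $\Gamma$-algebra $B$, and let $J$ be a maximal proper invariant ideal of $B$. Then $B/J$ is minimal. Moreover $J\cap\A=\{0\}$, since $\A$ is minimal. The canonical map $\A\to B/J$ is thus injective, and therefore bijective. Composing the quotient map with its inverse, we get the required morphism $B\to\A$.
\end{proof}

The next lemma shows that the generic objects added by $A$ remain generic after this enlargement.

\begin{lem}\label{regular}
Every invariant subalgebra $A$ of a minimal algebra $B$ is regular.
\end{lem}

\begin{proof}
Suppose that $b\in B$, $b\ne0$, is disjoint from all the elements of a maximal antichain $W$ of $A$. Let $\gamma_1b\lor\ldots\lor\gamma_nb=1$. Each $\gamma_iW$ is a maximal antichain of $A$, so there exist $w_i\in W$ such that $\gamma_1w_1\land\ldots\land\gamma_nw_n\ne0$. But this element is disjoint from every $\gamma_ib$, a contradiction.
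\end{proof}

\rem{These are Boolean forms of classical facts of topological dynamics. The Stone space of the algebra built in theorem~\ref{exist} is the universal minimal flow~\cite{el} of $\Gamma$, for the topology defined by $\F$. Lemma~\ref{regular} says that factor maps between minimal flows are semi-open. For minimal actions on Boolean algebras, see also~\cite{bb}.}

\subsection*{Chain conditions}

\begin{prop}\label{ccc}
If every finite subset of $\Gamma$ generates a finite group, the antichains of a minimal algebra are countable.
\end{prop}

\begin{proof}
Otherwise, for some $n$, there are pairwise disjoint elements $a_0,\ldots,a_n$, each of which has $n$ translates whose join is $1$. Let $K$ be a finite subgroup which contains all the elements of $\Gamma$ used for this. Take an ultrafilter $\mathfrak p$ and put $K_j=\{\delta\in K\;;\;\delta a_j\in\mathfrak p\}$. These $n+1$ sets are pairwise disjoint.

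If $\gamma_1a_j\lor\ldots\lor\gamma_na_j=1$, with $\gamma_i\in K$, then for each $\delta\in K$, one of the $\delta\gamma_i$ is in $K_j$. Thus $|K_j|\ge|K|/n$ for every $j$, which is impossible.
\end{proof}

\begin{prop}\label{kcc}
Let $\kappa$ be regular and uncountable. Suppose that a minimal algebra $B$ is the union of an increasing sequence $(B_\beta)_{\beta<\kappa}$ of invariant subalgebras of cardinality $<\kappa$. Then $B$ satisfies the $\kappa$-chain condition.
\end{prop}

\begin{proof}
Let $W$ be a maximal antichain of $B$. Choose $\beta_0<\beta_1<\ldots<\kappa$ such that each non zero element of $B_{\beta_n}$ meets an element of $W\cap B_{\beta_{n+1}}$. Let $A=\bigcup_nB_{\beta_n}$. Then $W\cap A$ is a maximal antichain of $A$, hence of $B$ by lemma~\ref{regular}. Therefore $W\subset A$, and $|A|<\kappa$.
\end{proof}

\section{Selectors}
In this section, we work in ZF + DC. Let $\Delta$ be the subgroup of $2^\NN$ (with addition modulo $2$) of the sequences with finite support. The cosets of $\Delta$ are called \emph{classes}. A \emph{selector} is a subset of $2^\NN$ which meets each class in exactly one point. A \emph{Vitali set} is a subset of $\RR$ which meets each coset of $\QQ$ in exactly one point.

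\begin{lem}\label{iota}
The map $\iota(x)=\sum_nx(n)/(n+2)!$ from $2^\NN$ into $\RR$ is injective, and $\iota(x)-\iota(y)\in\QQ$ if and only if $x,y$ are in the same class.
\end{lem}

\begin{proof}
We have $\sum_{k>m}1/k!<1/m!$ for $m\ge1$, which gives injectivity. Suppose that $\sum_{k\ge2}\epsilon_k/k!$ is rational, with $\epsilon_k\in\{-1,0,1\}$. For every large $m$, the number $m!\sum_{k>m}\epsilon_k/k!$ is an integer of absolute value $<1$, so it is $0$. Thus $\epsilon_k=0$ for every large $k$. The converse is clear.
\end{proof}

The implication from a discontinuous additive function to a selector is due to Larson and Zapletal~\cite{lz1}. We give a proof, in the form which we need.

\begin{lem}\label{seminorm}
Let $E$ be an abelian group with a complete invariant metric $d$. Let $p:E\to[0,\infty)$ satisfy $p(v+w)\le p(v)+p(w)$ and $p(nv)=|n|\,p(v)$ for $n\in\ZZ$. If there is no selector, then $p$ is continuous.
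\end{lem}

\begin{proof}
If $p\le M$ on a neighborhood $O$ of $0$, then $p\le M/n$ on the neighborhood $\{v\;;\;nv\in O\}$. Since $|p(v)-p(w)|\le p(v-w)$, it follows that $p$ is continuous.

Otherwise, by DC, there is a sequence $(v_n)$ such that $d(v_n,0)\le2^{-n}$ and $p(v_n)\ge n+\sum_{i<n}p(v_i)$. For $x\in2^\NN$, put $f(x)=p(\sum_nx(n)v_n)$. If $x\ne y$ are in the same class, and $n$ is the last place where they differ, then:
\[
f(x)+f(y)\ge p(v_n)-\sum_{i<n}p(v_i)\ge n.
\]
Thus the class of $x$ has only finitely many elements $y$ with $f(y)\le f(x)$. On each class, $f$ therefore attains its minimum, at finitely many points. Taking the lexicographically first one, we obtain a selector.
\end{proof}

\begin{thm}\label{conseq}
If there is no selector, then:\\
\emph{i)}~~There is no Vitali set.\\
\emph{ii)}~~Every seminorm on a Banach space is continuous; so is every additive map from a Banach space into a normed space.\\
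\emph{iii)}~~$\RR$ has no Hamel basis and no transcendence basis over $\QQ$.\\
\emph{iv)}~~The only automorphisms of the field $\CC$ are the identity and the conjugation. No field $\QQ_p$ embeds in $\CC$.\\
\emph{v)}~~There is a non zero real vector space on which every linear form is zero.
\end{thm}

\begin{proof}
i)~~Given a Vitali set, let $q(x)$ be the rational such that $\iota(x)-q(x)$ belongs to it. By lemma~\ref{iota}, $q$ is injective on each class. Select the $x$ for which $q(x)$ comes first in an enumeration of $\QQ$.

ii)~~Apply lemma~\ref{seminorm} to the seminorm, or to the norm of the additive map.

iii)~~A coordinate function of a Hamel basis is additive and discontinuous. A transcendence basis $T$ gives a non zero derivation of $\QQ(T)$. This extends uniquely to each finite extension of $\QQ(T)$ in $\RR$, hence to $\RR$. We get a non zero additive function which vanishes on $\QQ$, contrary to (ii).

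iv)~~An automorphism of $\CC$ is continuous by (ii), so it fixes $\RR$. An embedding of $\QQ_p$ would be continuous by lemma~\ref{seminorm}; but the powers of the prime $p$ tend to $0$ in $\QQ_p$ and not in $\CC$.

v)~~Take the quotient of $\ell^2$ by the dense subspace of the sequences with finite support, and apply (ii).
\end{proof}

\section{Well orderable subsets of $\RR$}
We now build models which contain a long sequence of distinct classes, but no sequence of distinct reals of the same length.

In $\M$, let $\kappa$ be a regular uncountable cardinal and $\theta\ge\kappa$ a cardinal. For each $\alpha<\theta$, we take:

$\bullet$~~a copy $K_\alpha$ of the algebra of clopen subsets of $2^\NN$, on which a copy $\Delta_\alpha$ of $\Delta$ acts by translation;\\
$\bullet$~~a Boolean algebra $L_\alpha$, with an action of a group $\Lambda_\alpha$, such that each non zero element has finitely many translates whose join is $1$.

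The action of $\Delta_\alpha$ on $K_\alpha$ also has this last property. Let $\Gamma$ be the direct sum of the groups $\Delta_\alpha\times\Lambda_\alpha$. For $S\subset\theta$, let $H_S$ be the normal subgroup of the elements whose components in $S$ are trivial. The filter $\F$ is generated by the $H_S$ with $|S|<\kappa$; it is closed under intersections of fewer than $\kappa$ groups.

The free product $A$ of all the $K_\alpha$ and $L_\alpha$ is a $\Gamma$-algebra. It is minimal: a non zero element is above a finite meet of non zero elements of distinct factors, and these can be translated independently. By theorem~\ref{exist}, we embed $A$ in a minimal retractive algebra $\A$. Let $\N$ be the symmetric model of $\A$. It satisfies UF, by theorem~\ref{uf}.

\begin{lem}\label{classes}
Suppose that, in $\M$, we have $2^{[\Gamma:H_S]}<\theta$ whenever $|S|<\kappa$. Then, in $\N$:\\
\emph{i)}~~there is an injection from $\theta$ into $2^\NN/\Delta$;\\
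\emph{ii)}~~there is no injection from $\theta$ into $2^\NN$;\\
\emph{iii)}~~there is no selector, and no injection from $\RR/\QQ$ into $\RR$.
\end{lem}

\begin{proof}
i)~~Let $c_{\alpha,n,i}\in K_\alpha$ be the clopen set $\{x\;;\;x(n)=i\}$, and put:
\[
\dot x_\alpha=\{(\langle\check n,\check\imath\rangle,c_{\alpha,n,i})\;;\;n\in\NN,\ i<2\}.
\]
This is a symmetric name of an element $x_\alpha$ of $2^\NN$. If $\delta$ is the component of $\gamma$ in $\Delta_\alpha$, the value of $\gamma\dot x_\alpha$ is $x_\alpha+\delta$. The class of $x_\alpha$ thus has the name $\{(\gamma\dot x_\alpha,1)\;;\;\gamma\in\Gamma\}$, which is fixed by $\Gamma$. Therefore the sequence of these classes is in $\N$.

By lemma~\ref{regular}, $G\cap A$ is generic for $A$. If $\alpha\ne\beta$, each non zero element of $A$ meets $c_{\alpha,n,0}\land c_{\beta,n,1}$ for all large $n$. Hence $x_\alpha$ and $x_\beta$ differ at infinitely many places.

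ii)~~Let $g:\theta\to2^\NN$ be in $\N$. Lemma~\ref{subsets} gives a non empty $S$, $|S|<\kappa$, and $u:\theta\times\NN\to\A^{H_S}$ in $\M$, such that $g(\xi)(n)=1\Leftrightarrow u(\xi,n)\in G$. The index of $H_S$ is infinite so, by lemma~\ref{size}, $\M$ has at most $2^{[\Gamma:H_S]}<\theta$ sequences of elements of $\A^{H_S}$. Thus $u(\xi,\cdot)=u(\xi',\cdot)$ for some $\xi\ne\xi'$, and $g(\xi)=g(\xi')$.

iii)~~This follows from (i), (ii) and lemma~\ref{iota}.
\end{proof}

\begin{thm}\label{model1}
Let $\lambda$ be an infinite cardinal of $\M$. There is a symmetric model, with the same cardinals as $\M$, which satisfies {\rm ZF + DC$_\lambda$ + UF}, and in which there is no selector and no injection from $\RR/\QQ$ into $\RR$.\\
In particular, if {\rm ZF} is consistent, then {\rm ZF + DC + UF} is consistent with all the conclusions of theorem~\ref{conseq}.
\end{thm}

\begin{proof}
Take $\kappa=\lambda^+$, $\theta=(2^\lambda)^+$, $L_\alpha=\{0,1\}$ and $\Lambda_\alpha$ trivial. Then $[\Gamma:H_S]\le\lambda$ for $|S|<\kappa$, so that lemma~\ref{classes} applies. By proposition~\ref{ccc}, the antichains of $\A$ are countable. Cardinals are therefore preserved, and DC$_\lambda$ holds by proposition~\ref{dc}.
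\end{proof}

\begin{thm}\label{model2}
Let $\kappa$ be inaccessible in $\M$. There is a symmetric model of {\rm ZF + DC + UF} in which $\kappa=\omega_1$, every well orderable set of reals is countable, and there is no selector. If $\kappa$ is measurable in $\M$, then $\omega_1$ is measurable in this model.
\end{thm}

\begin{proof}
Take $\theta=\kappa$. Let $L_\alpha$ be the regular open algebra of the tree of finite sequences of elements of $\omega+\alpha$, and $\Lambda_\alpha$ the group of all its automorphisms. Below each non zero $a\in L_\alpha$, there is a maximal antichain made of exactly $|\omega+\alpha|$ nodes; so the algebra of the elements $\le a$ is isomorphic to $L_\alpha^{|\omega+\alpha|}$. Thus, if $a\ne0,1$, some automorphism exchanges $a$ and $\neg a$. This is the property required of $L_\alpha$.

Since $\kappa$ is inaccessible, we have $2^{[\Gamma:H_S]}<\kappa$ for $|S|<\kappa$, and lemma~\ref{classes} applies. The algebras $\A^{H_\beta}$, for $\beta<\kappa$, are invariant because $H_\beta$ is normal. They have cardinality $<\kappa$ by lemma~\ref{size}, and their union is $\A$. By proposition~\ref{kcc}, $\A$ satisfies the $\kappa$-chain condition. Hence $\kappa$ remains a cardinal, and $\N$ satisfies DC by proposition~\ref{dc}.

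The ultrafilter $G\cap L_\alpha$ is generic for $L_\alpha$, and it has a symmetric name. Thus each $\alpha<\kappa$ is countable in $\N$, and $\kappa=\omega_1$. By lemma~\ref{classes}(ii), every well orderable set of reals is countable.

Now let $\D\in\M$ be a $\kappa$-complete non principal ultrafilter on $\kappa$, and let $(Z_n)\in\N$ be a sequence of subsets of $\kappa$. Lemma~\ref{subsets} gives $u:\kappa\times\NN\to\A^H$ with $\xi\in Z_n\Leftrightarrow u(\xi,n)\in G$. The map $\xi\mapsto u(\xi,\cdot)$ takes fewer than $\kappa$ values, so it is constant on some $D\in\D$. Each $Z_n$ either contains $D$ or is disjoint from $D$. It follows that $\D$ generates, in $\N$, a countably complete non principal ultrafilter on $\omega_1$.
\end{proof}

\rem{The inaccessible cardinal is necessary. By a classical argument of Specker, if DC holds and $\omega_1$ does not inject into $\RR$, then $\omega_1$ is inaccessible in $L$.}

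\section{The problem of measure}
In this section, $\kappa$ is a measurable cardinal of $\M$, $\D$ is a $\kappa$-complete non principal ultrafilter on $\kappa$, and $\TT=\RR/\ZZ$. We build a retractive algebra which adds random points $x_\alpha\in\TT$ for $\alpha<\kappa$. The group will be able to translate $x_\alpha$ by any real added before it.

A \emph{probability algebra} is a complete Boolean algebra with a strictly positive, countably additive probability, always denoted by $\mu$. We use the following classical facts~\cite{fr,ko}.

$\bullet$~~A measure preserving homomorphism between probability algebras is injective and preserves all joins.\\
$\bullet$~~A Boolean algebra with a finitely additive probability has a \emph{metric completion}, for the pseudometric $\mu(a\sd b)$. It is a probability algebra, on which the measure preserving automorphisms still act.\\
$\bullet$~~A probability algebra is the measure algebra of a probability space on which its measure preserving automorphisms act as point maps (its Stone space).\\
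$\bullet$~~A group is \emph{amenable} if each of its actions by continuous affine maps, on a non empty compact convex subset of a locally convex space, has a fixed point. Abelian groups are amenable, and amenability is preserved by group extensions and unions of chains.\\
$\bullet$~~(Sikorski) A homomorphism from a subalgebra of $B$ into a complete algebra extends to $B$. Two homomorphisms $f,g$, defined on two subalgebras of $B$, have a common extension to the subalgebra they generate if $b\land c=0$ implies $f(b)\land g(c)=0$.

\subsection*{The algebra $\A$}
We work in $\M$. By induction on $\alpha<\kappa$, we define an amenable group $\Gamma_\alpha$ and two probability algebras $\A_\alpha\subset\A'_\alpha$, all of cardinality $<\kappa$. The group $\Gamma_\alpha$ acts on $\A'_\alpha$, preserving $\mu$ and $\A_\alpha$.

We denote by $F_\alpha$ the Boolean algebra of all functions $u:\Gamma_\alpha\to\A_\alpha$, with the action $(\gamma u)(\gamma\delta)=\gamma(u(\delta))$. We identify $\A_\alpha$ with the constant functions. We also define a homomorphism $h_\alpha:F_\alpha\to\A'_\alpha$. The following conditions will hold for $\beta<\alpha$:

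(a)~~$\Gamma_\beta\subset\Gamma_\alpha$, and we have a homomorphism $\rho_\beta:\Gamma_\alpha\to\Gamma_\beta$ which is the identity on $\Gamma_\beta$. These maps extend one another as $\alpha$ increases, and $\rho_\beta\rho_{\beta'}=\rho_\beta$ for $\beta<\beta'$.\\
(b)~~$\A'_\beta\subset\A_\alpha$, with the same measure, and each $\gamma\in\Gamma_\alpha$ acts on $\A'_\beta$ as $\rho_\beta(\gamma)$.\\
(c)~~$h_\alpha$ commutes with $\Gamma_\alpha$, is the identity on $\A_\alpha$, and $h_\alpha(u\circ\rho_\beta)=h_\beta(u)$ for $u\in F_\beta$.

We identify $F_\beta$ with a subalgebra of $F_\alpha$ by $u\mapsto u\circ\rho_\beta$. By (b), each $\gamma\in\Gamma_\alpha$ acts on it as $\rho_\beta(\gamma)$.

\emph{Definition of $\Gamma_\alpha$ and $\A_\alpha$.} The group $\Gamma_0$ is trivial and $\A_0=\{0,1\}$. If $\alpha$ is a limit, $\Gamma_\alpha$ is the union of the previous groups, and $\A_\alpha$ is the metric completion of the union of the previous algebras.

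To go from $\alpha$ to $\alpha+1$, let $\Omega$ be the Stone space of $\A'_\alpha$. Then $\A_{\alpha+1}$ is the measure algebra of $\Omega\times\TT$, with Lebesgue measure on $\TT$. Let $T_\alpha$ be the abelian group of measurable maps $r:\Omega\to\TT$, on which $\Gamma_\alpha$ acts by $\gamma r=r\circ\gamma^{-1}$. We put $\Gamma_{\alpha+1}=T_\alpha\rtimes\Gamma_\alpha$, and $\rho_\alpha$ is the projection onto $\Gamma_\alpha$. This group is amenable. It acts on $\Omega\times\TT$ by:
\[
r\cdot(\omega,t)=(\omega,t-r(\omega)),\qquad\gamma\cdot(\omega,t)=(\gamma\omega,t),
\]
and it preserves the measure, by Fubini's theorem. Let $x_\alpha$ be the random variable $(\omega,t)\mapsto t$. For the induced action on random variables:

$(*)$\hspace{2em}\emph{$\Gamma_\alpha$ fixes $x_\alpha$, and each $r\in T_\alpha$ sends $x_\alpha$ to $x_\alpha+r$.}

Conditions (a) and (b) are clear. The next lemma completes the induction; all cardinalities remain $<\kappa$, because $\kappa$ is inaccessible.

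\begin{lem}\label{step}
Given $\Gamma_\alpha$ and $\A_\alpha$, there exist $\A'_\alpha$ and $h_\alpha$ which satisfy \emph{(c)}.
\end{lem}

\begin{proof}
The union $g$ of the $h_\beta$, for $\beta<\alpha$, takes its values in $\A_\alpha$ and commutes with $\Gamma_\alpha$. Let $J$ be the ideal of $F_\alpha$ generated by the elements $u\sd g(u)$, for $u\in F_\beta$ and $\beta<\alpha$. It is invariant.

We show that no $a\in\A_\alpha$, $a\ne0$, belongs to $J$; we may suppose $\alpha>0$. Each element of $J$ is below an element $\bigvee_j(u_j\sd g(u_j))$, where $u_1,\ldots,u_n$ is a partition of $1$ in some $F_\beta$. The $g(u_j)$ also form a partition of $1$; choose $i$ with $a\land g(u_i)\ne0$. Let $b\in\A_\beta$ be the join of the values of $u_i$. We have $u_i\le b$, hence $g(u_i)\le g(b)=b$. But $b$ is also the join of these values in $\A_\alpha$, so one of them meets $a\land g(u_i)$. Thus $a\land g(u_i)\land u_i$ is a non zero element of $F_\alpha$. It is below $a$, and disjoint from every $u_j\sd g(u_j)$. This proves the assertion.

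Therefore $\A_\alpha$ is an invariant subalgebra of $Q=F_\alpha/J$. The finitely additive probabilities on $Q$ which extend $\mu$ form a compact convex subset of $[0,1]^Q$, invariant under $\Gamma_\alpha$. It is non empty: compose $\mu$ with a retraction $Q\to\A_\alpha$ given by Sikorski's theorem. By amenability, it contains an invariant probability. We take for $\A'_\alpha$ the corresponding metric completion of $Q$, and for $h_\alpha$ the canonical map. It preserves the measure on $\A_\alpha$, which we identify with its image. It extends $g$, because it vanishes on $J$.
\end{proof}

We now put $\Gamma=\bigcup_{\alpha<\kappa}\Gamma_\alpha$ and $\A=\bigcup_{\alpha<\kappa}\A_\alpha$. Since every countable subset of $\A$ is contained in some $\A_\alpha$, this is a probability algebra, and $\Gamma$ preserves $\mu$. Let $H_\alpha$ be the kernel of $\rho_\alpha:\Gamma\to\Gamma_\alpha$. The $H_\alpha$ form a decreasing sequence of normal subgroups; they generate a normal filter $\F$, closed under intersections of fewer than $\kappa$ groups. The group $H_\alpha$ contains $T_\alpha$ and fixes each element of $\A_\alpha$. In particular, $\A$ is a $\Gamma$-algebra.

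Let $F$ be the algebra of the functions $\Gamma\to\A$ which are constant on the cosets of some $H_\beta$. Such a function has fewer than $\kappa$ values, so that $F=\bigcup_\alpha F_\alpha$. The union of the $h_\alpha$ is a morphism $h:F\to\A$, which is the identity on constant functions.

\begin{prop}\label{retr}
The algebra $\A$ is retractive.
\end{prop}

\begin{proof}
Let $\A$ be a regular invariant subalgebra of a $\Gamma$-algebra $B$. By induction, we build an increasing sequence of homomorphisms $k_\alpha:B^{H_\alpha}\to\A^{H_\alpha}$, each of which is the identity on $\A^{H_\alpha}$. We do not ask them to commute with $\Gamma$.

The algebra $\A^{H_\alpha}$ is complete. By Sikorski's theorems, it is enough to check the following: if $\beta<\alpha$, $b\in B^{H_\beta}$, $a\in\A^{H_\alpha}$ and $b\land a=0$, then $k_\beta(b)\land a=0$. Now $b$ is disjoint from $\eta a$ for every $\eta\in H_\beta$. By regularity, it is disjoint from their join $a'$, which is in $\A^{H_\beta}$. Hence $k_\beta(b)\land a\le k_\beta(b)\land a'=k_\beta(b\land a')=0$.

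Let $k:B\to\A$ be the union of the $k_\alpha$. For $b\in B$, we define $\Phi(b):\Gamma\to\A$ by:
\[
\Phi(b)(\gamma)=\gamma\,k(\gamma^{-1}b).
\]
If $b\in B^{H_\beta}$, then $\gamma^{-1}b\in B^{H_\beta}$ by normality, and therefore $k(\gamma^{-1}b)\in\A^{H_\beta}$. It follows that $\Phi(b)(\gamma\eta)=\Phi(b)(\gamma)$ for $\eta\in H_\beta$; thus $\Phi(b)\in F$. The map $\Phi$ is a homomorphism. It commutes with $\Gamma$, since $\Phi(\delta b)(\delta\gamma)=\delta(\Phi(b)(\gamma))$. If $a\in\A$, then $\Phi(a)$ is the constant function $a$. Therefore $h\circ\Phi$ is the required morphism.
\end{proof}

Let $\N$ be the symmetric model of $\A$. It satisfies UF by theorem~\ref{uf}. The antichains of $\A$ are countable so, by proposition~\ref{dc}, $\N$ satisfies DC and has the same reals as $\M[G]$.

\subsection*{The measure}
We recall how reals are represented in a random extension. A real random variable $f\in\M$ on $\A$ gives the name of a Dedekind cut $\dot f=\{(\check q,[q<f])\;;\;q\in\QQ\}$, and every real of $\M[G]$ is some $\dot f_G$. This evaluation preserves constants, sums, and limits of almost everywhere convergent sequences of $\M$. If $f=f'$ on an element of $G$, then $\dot f_G=\dot f'_G$. The same holds for $\TT$, which we identify with $[0,1)$. Here, each $f$ is measurable for some $\A_\alpha$, and $f\mapsto\dot f$ commutes with $\Gamma$; thus $\dot f$ is symmetric.

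Following~\cite{so2}, for any name $\dot X$ and $a\in\A$, we put in $\M$:
\[
\nu_{\dot X}(a)=\lim_{\alpha\to\D}\ \mu(a\land\|\dot x_\alpha\in\dot X\|).
\]
Since $\D$ is $\kappa$-complete and $2^{\aleph_0}<\kappa$, this limit is attained on a set in $\D$. Hence $\nu_{\dot X}$ is a countably additive measure on $\A$, and $\nu_{\dot X}\le\mu$. Let $f_{\dot X}$ be its Radon--Nikodym density, with values in $[0,1]$. For $X=\dot X_G$, we define $m(X)=(\dot f_{\dot X})_G$.

\begin{lem}\label{measure}\ \\
\emph{i)}~~$m$ is well defined, countably additive, and $m(\TT)=1$.\\
\emph{ii)}~~The restriction of $m$ to $\mathcal P(\TT)\cap\N$ belongs to $\N$.\\
\emph{iii)}~~If $X\in\N$, $X\subset\TT$ and $t\in\TT$, then $m(X-t)=m(X)$.
\end{lem}

\begin{proof}
i)~~If $a\in G$ forces $\dot X=\dot Y$, then $\nu_{\dot X}$ and $\nu_{\dot Y}$ agree below $a$; so $f_{\dot X}=f_{\dot Y}$ on $a$. Thus $m$ is well defined. If $\dot X$ is forced to be $\TT$, then $\nu_{\dot X}=\mu$, so that $m(\TT)=1$.

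Let $X$ be the union of a sequence of pairwise disjoint sets $X_n$. Take in $\M$ a name $\dot X$ and a sequence of names $\dot X_n$ for these sets, and $a\in G$ which forces that $\dot X$ is the disjoint union of the $\dot X_n$. For $c\le a$ and every $\alpha$, we have:
\[
\mu(c\land\|\dot x_\alpha\in\dot X\|)=\sum_n\mu(c\land\|\dot x_\alpha\in\dot X_n\|).
\]
Choosing an $\alpha$ at which these countably many terms all attain their limits, we get $\nu_{\dot X}(c)=\sum_n\nu_{\dot X_n}(c)$. Therefore $f_{\dot X}=\sum_nf_{\dot X_n}$ on $a$, and $m(X)=\sum_nm(X_n)$.

ii)~~Let $\gamma\in\Gamma$. By $(*)$, it fixes $\dot x_\alpha$ for all large $\alpha$. Since it preserves $\mu$, we have $\nu_{\gamma\dot X}(\gamma a)=\nu_{\dot X}(a)$, that is $f_{\gamma\dot X}=\gamma f_{\dot X}$. Let $\Sigma$ be an invariant set of symmetric names which contains a name of each subset of $\TT$ in $\N$. Then $\{(\langle\dot X,\dot f_{\dot X}\rangle,1)\;;\;\dot X\in\Sigma\}$ is a symmetric name. Its value is the restriction of $m$ to a set which contains $\mathcal P(\TT)\cap\N$.

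iii)~~Let $\dot X$ be a symmetric name of $X$, and $r$ a random variable such that $t=\dot r_G$. Let $\dot Y$ be a name for $\{y\in\TT\;;\;y+\dot r\in\dot X\}$; its value is $X-t$. Fix $a\in\A$. For every large $\alpha$, we have $a\in\A_\alpha$, the variable $r$ is measurable for $\A_\alpha$, and $H_\alpha$ fixes $\dot X$. Then $r$ is represented by an element of $T_\alpha\subset H_\alpha$. This element fixes $a$ and $\dot X$, preserves $\mu$ and, by $(*)$, sends $x_\alpha$ to $x_\alpha+r$. Therefore:
\[
\mu(a\land\|\dot x_\alpha\in\dot X\|)=\mu(a\land\|\dot x_\alpha+\dot r\in\dot X\|)=\mu(a\land\|\dot x_\alpha\in\dot Y\|).
\]
It follows that $\nu_{\dot X}(a)=\nu_{\dot Y}(a)$. Since $a$ is arbitrary, $f_{\dot X}=f_{\dot Y}$ and $m(X)=m(X-t)$.
\end{proof}

\begin{thm}\label{model3}
If {\rm ZFC} is consistent with a measurable cardinal, then {\rm ZF + DC + UF} is consistent with the conjunction of the following statements:\\
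\emph{i)}~~Lebesgue measure extends to a countably additive, translation invariant measure, defined on all subsets of $\RR$.\\
\emph{ii)}~~There is no selector.
\end{thm}

\begin{proof}
We argue in $\N$, where $m$ is a countably additive, translation invariant probability on $\mathcal P(\TT)$, by lemma~\ref{measure}.

i)~~For $X\subset\RR$ and $t\in\TT$, let $N_X(t)\le\infty$ be the number of points of $X$ above $t$. We put $m_1(X)=\int N_X\,dm$. This is a countably additive, translation invariant measure on $\mathcal P(\RR)$, and $m_1([0,1))=1$. It therefore agrees with Lebesgue measure on Borel sets, and so on all Lebesgue measurable sets.

ii)~~Two non dyadic points of $\TT$ differ by a dyadic rational if and only if their binary expansions are in the same class. A selector would thus divide the set of non dyadic points, which has measure $1$, into a countable infinity of translates of one set. This is impossible.
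\end{proof}

\begin{cor}
In the model of theorem~\ref{model3}, Lebesgue measure on $\RR^n$ has a countably additive, translation invariant extension to all subsets, for every $n$. It has such an extension invariant under all isometries if and only if $n\le2$.
\end{cor}

\begin{proof}
Define $m_{n+1}(X)=\int m_n(X_s)\,dm_1(s)$, where $X_s$ is the section of $X$ at $s$. By monotone convergence, these measures are countably additive. They are translation invariant and give measure $1$ to the unit cube.

For $n=1$, take the mean of $m_1$ and of its image by a reflection. For $n=2$, let $R_t$ be the rotation of angle $2\pi t$ about the origin. The measure $X\mapsto\int m_2(R_tX)\,dm(t)$ extends Lebesgue measure and is invariant under translations and rotations; take again the mean with its image by a reflection. For $n\ge3$, there is no such extension, because UF implies the Hahn--Banach theorem, hence the Banach--Tarski paradox~\cite{pa}.
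\end{proof}

\end{document}
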